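\documentclass[a4paper]{article}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Heat kernel, Martin compactification and $\boldsymbol{L^p}$ heat dynamics of arithmetic locally symmetric spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove matching upper and lower bounds for the heat kernel of a non-compact arithmetic locally symmetric space of arbitrary $\Q$-rank. The bounds hold for all times $t\ge1$ and are uniform as both points go to infinity. We deduce the order of magnitude of the Green function and determine the Martin compactification for every negative eigenvalue. Its boundary consists of positive Eisenstein series, and in $\Q$-rank at least two it is a proper quotient of the geodesic compactification. We also find the $L^p$ norms of the heat kernel up to constant factors. Heat released at a distant point reaches equilibrium abruptly, and this takes $p$ times as long in $L^p$ as in $L^1$.

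\medskip
\noindent\emph{Keywords:} Locally symmetric spaces, heat kernel, Eisenstein series, Martin compactification, $L^p$ heat semigroups.
\end{abstract}

\section{Introduction}

This paper determines the size of the heat kernel $k_t(x,y)$ of a non-compact locally symmetric space $M=\Gamma\backslash X$ of finite volume. Here $X$ is a symmetric space of non-compact type and $\Gamma$ is a torsion free arithmetic group of any $\Q$-rank $r\ge1$.

Two problems call for such a result. The first is the behavior of the heat semigroup $e^{-t\Delta}$ on $L^p(M)$. Ji and Weber \cite{JW} showed that the $L^p$ spectrum contains a parabolic region and that shifts of the semigroup are subspace chaotic for $1<p<2$. They also predicted that every proper rational parabolic subgroup $R$ contributes a region with apex $4|\rho_R|^2/pp'$, where $1/p+1/p'=1$. Spectral information of this kind does not say where heat goes or how long it takes to spread. The second problem is to find the Martin compactification of $M$. This requires the Green function in all directions, including those close to the walls of the Weyl chambers.

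We first review earlier work. On $X$ itself the heat kernel $h_t$ is known. Anker and Ji proved the following estimate for $d_X(x,y)\le\mathrm{const}\cdot(1+t)$, and Anker and Ostellari removed this restriction.

\begin{theorem}[\cite{AJ,AO}]\label{AO}
Let $\sigma=\sigma(x,y)$ be the vector valued distance on $X$ and $\rho_X$ the half sum of the positive restricted roots, counted with their multiplicities $m_\alpha$. For $t>0$ and $x,y\in X$,
\[
h_t(x,y)\asymp t^{-\frac{\dim X}2}\,e^{-t|\rho_X|^2-\ip{\rho_X}{\sigma}-\frac{|\sigma|^2}{4t}}\prod_\alpha(1+\ip\alpha\sigma)(1+t+\ip\alpha\sigma)^{\frac{m_\alpha+m_{2\alpha}}2-1},
\]
where $\alpha$ runs through the positive indivisible restricted roots.
\end{theorem}

The Martin compactifications of $X$ are determined in \cite{GJT}. On quotients, Davies and Mandouvalos \cite{DM}, Weber \cite{We}, and Anker and Zhang \cite{AZ} bounded the heat kernel in terms of Poincar\'e series. To our knowledge, matching bounds have not been obtained for irreducible lattices of higher $\Q$-rank. Ji and MacPherson \cite{JM} parametrized the minimal Martin boundary of $M$ for negative eigenvalues by the geodesic boundary $M(\infty)$. Such a parametrization does not decide which sequences converge in the Martin compactification, or whether there are non-minimal boundary points.

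We now describe our results, using notation explained in Section \ref{prelim}. Let $\fa$ be the Euclidean space of dimension $r$ that carries the $\Q$-roots. We write $\Sigma$ for the positive indivisible roots, $\Pi$ for the simple roots, $\fa^+$ for the closed positive chamber and $W$ for the Weyl group. Put
\[
n_\beta=\dim\mathfrak g_\beta+2\dim\mathfrak g_{2\beta},\quad \rho=\tfrac12\sum_{\beta\in\Sigma}n_\beta\beta,\quad \kappa_\beta=\tfrac12n_\beta|\beta|^2,\quad \Sigma(w)=\{\beta\in\Sigma:w^{-1}\beta<0\}.
\]
Each minimal rational parabolic subgroup $P$ has a height function $H_P:X\to\fa$. A point $x$ is \emph{$P$-reduced} if $H_P(x)\in\fa^+$, and every point is $P$-reduced for some $P$. Let $W(P,Q)\subset W$ be the set of positions of the $\Gamma$-conjugates of $Q$ relative to $P$. It is all of $W$ if $P$ and $Q$ are $\Gamma$-conjugate. Define
\begin{equation}\label{Theta}
\Theta_t^{P,Q}(H,H')=\frac{e^{-t|\rho|^2+\ip\rho{H+H'}}}{(4\pi t)^{r/2}}\sum_{w\in W(P,Q)}\ \int\limits_{[0,\infty)^{\Sigma(w)}}\!\!\exp\Big(\sum_\beta\kappa_\beta u_\beta-\frac{|H-wH'+\sum_\beta u_\beta\beta|^2}{4t}\Big)du .
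\end{equation}
The term $w=1$ involves no integration. Our main result is the following.

\medskip\noindent{\bf Theorem \ref{main}.} {\it There is a constant $C$ such that for all $t\ge1$, all $P$-reduced $x$ and all $Q$-reduced $y$,
\[
e^{-C(1+d(x,y)/t)}\le\frac{k_t(x,y)}{\Theta^{P,Q}_t(H_P(x),H_Q(y))}\le e^{C(1+d(x,y)/t)},
\]
where $d$ is the distance in $M$.}\medskip

Thus $k_t\asymp\Theta_t^{P,Q}$ in the range $d\le\mathrm{const}\cdot t$ of Anker and Ji. Outside this range the error has the size of the change in $e^{-d^2/4t}$ under a bounded displacement, and heights locate a point only up to such a displacement.

If one point is fixed, the bound has a closed form. Let $\pi:\fa\to\fa^+$ be the nearest point projection.

\medskip\noindent{\bf Corollary \ref{onepoint}.} {\it Fix $x_0\in M$. For $t\ge1$ and $P$-reduced $y$, put $H=H_P(y)$ and $Z=\pi(H-2t\rho)$. Then
\begin{equation}\label{closed}
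k_t(x_0,y)=e^{O(1+|H|/t)}\;e^{-|Z|^2/4t}\prod_{\alpha\in\Pi}\Big(1+\frac{\ip\alpha Z}{\sqrt t}\Big)^{-1}.
\end{equation}}

Integration over $t$ gives the order of the Green function (Theorem \ref{green}). We then solve the second problem.

\medskip\noindent{\bf Theorem \ref{martin}} (abridged){\bf .} {\it Let $a>0$. Every point of the Martin boundary of $\Delta+a$ on $M$ is minimal and is a normalized Eisenstein series. The identity of $M$ extends to a continuous map from the geodesic compactification onto the Martin compactification. This map is injective if and only if $r=1$.}\medskip

We also determine the fibers of the map. Mazzeo and Vasy \cite{MV} found a similar collapse, caused by $L^2$ eigenfunctions, for products of two asymptotically hyperbolic manifolds.

For the first problem, let $\rho_I$ be the projection of $\rho$ to the orthogonal complement of $I\subset\Pi$, and let $r_I=r-|I|$. So $\rho_I=\rho_R$ for a parabolic subgroup $R$ of type $I$.

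\medskip\noindent{\bf Theorem \ref{Lp}.} {\it Let $1<p<\infty$. Uniformly for $t\ge1$ and $P$-reduced $x$ with $H=H_P(x)$,
\begin{equation}\label{Lpformula}
\|k_t(x,\cdot)\|_{L^p(M)}\asymp\sum_{I\subset\Pi}t^{-\frac{r_I}{2p'}}\exp\Big(\frac2{p'}\ip{\rho_I}H-\frac{4|\rho_I|^2}{pp'}\,t\Big).
\end{equation}}

The apexes predicted in \cite{JW} are therefore the rates at which the $L^p$ norm decays before equilibrium is reached. The case $p=2$ gives
\[
k_t(x,x)\asymp\sum_{I\subset\Pi}t^{-r_I/2}e^{2\ip{\rho_I}H-t|\rho_I|^2}\qquad(t\ge2).
\]
Corollary \ref{cutoff} shows that for all $1\le p<\infty$ equilibrium in $L^p$ sets in abruptly, at an explicit time $pT(x)$.

The proof of Theorem \ref{main} avoids the spectral expansion, whose terms oscillate. A Harnack inequality replaces $k_t$ by its constant term in both variables. This constant term is a Gaussian integrated against finitely many \emph{positive} measures, whose Laplace transforms are scattering coefficients of Eisenstein series. We factor these measures into measures of rank one, following the method of Gindikin--Karpelevich and Langlands \cite{La}, and bound each factor from both sides by counting horoballs. A related geometric reading of rank one scattering matrices is due to Ji and Zworski \cite{JZ}.

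\section{Preliminaries}\label{prelim}

Let $\mathbf G$ be a connected semisimple algebraic group over $\Q$ of $\Q$-rank $r\ge1$. Let $X$ be the symmetric space of $G=\mathbf G(\R)$, with the Killing metric, and $\Gamma\subset\mathbf G(\Q)$ a torsion free arithmetic subgroup. We put $\Delta=-\mathrm{div}\,\mathrm{grad}$ and regard functions on $M$ as $\Gamma$-invariant functions on $X$. The positive constants $c,C$, and those implied by $\asymp$ and $O$, depend only on $M$, on the heights chosen below, and on parameters that have been fixed.

\subsection{Harnack inequalities}

We have $k_t(x,y)=\sum_{\gamma\in\Gamma}h_t(x,\gamma y)$. Since $X$ is homogeneous, the local parabolic Harnack inequality holds on $X$ with uniform constants. It gives
\begin{align}
k_t(x,y)&\le C_D\,k_{t+1}(x,y')&&(t\ge1,\ d(y,y')\le D),\label{moser}\\
k_t(x,y)&\le C\,k_2(x,y)&&(t\le1,\ d(x,y)\ge1).\label{small}
\end{align}
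For \eqref{small}, extend $k_t(\cdot,y)$ near $x$ by zero to $t\le0$. We also need an inequality at equal times.

\begin{lemma}\label{harnack}
Fix $D>0$. If $t\ge1$, $d(x,x')\le D$ and $d(y,y')\le D$, then $k_t(x',y')=e^{O(1+d(x,y)/t)}k_t(x,y)$.
\end{lemma}

\begin{proof}
The vector valued distance is Lipschitz in each variable. So Theorem \ref{AO} gives the same statement for $h_t$ and $d_X$. It also gives $\log h_t=-d_X^2/4t+O(t+d_X)$ for $t\ge1$.

Choose lifts with $d_X(x,y)=d(x,y)=:d$ and $d_X(x,x'),d_X(y,y')\le D$. Let $n$ be the number of $\gamma$ with $d_X(y,\gamma y)\le2$. These $\gamma$ show that $k_t(x,y)\ge ne^{-C(t+d)-d^2/4t}$. A unit ball contains at most $n$ points of $\Gamma y$, and a ball of radius $j\ge1$ is covered by $e^{Cj}$ unit balls. Hence the $\gamma$ with $d_X(x,\gamma y)\ge L(t+d)+1$ contribute at most
\[
n\sum_{j\ge L(t+d)}e^{C(t+j)-j^2/4t}\le2ne^{-L^2(t+d)^2/8t}\le\tfrac12k_t(x,y),
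\]
if $L$ is a large constant. Applying the statement for $h_t$ to the other $\gamma$ gives $k_t(x',y')\ge e^{-C(1+d/t)}k_t(x,y)$. The reverse inequality follows by symmetry.
\end{proof}

\subsection{Locally symmetric spaces}

We collect standard facts. References are \cite{Bo,BJ} for reduction theory, \cite{Bo2,JM} for horocyclic coordinates and \cite{AB} for buildings. All parabolic subgroups are rational, and we denote them by their groups of real points. The letters $P,Q$ always denote minimal ones. We write $[R]$ for the $\Gamma$-conjugacy class of $R$ and $\Gamma_R=\Gamma\cap R$.

\subsubsection{$\Q$-roots and the Weyl chamber}

Conjugation under $\mathbf G(\Q)$ identifies the Lie algebras of the split components of all minimal parabolic subgroups with one Euclidean space $\fa=\fa^*$. The symbols $\Sigma,\Pi,W,\rho,\kappa_\beta$ have the meaning given in the introduction. Let $(\varpi_\alpha)$ be the basis dual to $\Pi$, and put $\delta_\beta=\ip\rho\beta-\kappa_\beta$. Then
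\begin{equation}\label{delta}
\delta_\beta=0\quad(\beta\in\Pi),\qquad\delta_\beta>0\quad(\beta\in\Sigma\setminus\Pi).
\end{equation}
Indeed, $s_\alpha\rho=\rho-n_\alpha\alpha$ for $\alpha\in\Pi$, and simple reflections, which preserve $\kappa$, lower any other $\beta\in\Sigma$ step by step to a simple root.

For $I\subset\Pi$ let $\fa_I=I^\perp$, and write $V=V_I+V^I$ with $V_I\in\fa_I$ and $V^I\in\mathrm{span}\,I$. If $V\in\fa^+$, then $V_I\in\fa^+$ and $V^I$ is a combination of $I$ with non-negative coefficients. If $V$ is an interior point of $\fa^+$, these coefficients are positive and $\ip{V_I}\alpha>0$ for $\alpha\notin I$. We put $I(V)=\{\alpha\in\Pi:\ip\alpha V=0\}$. The reflections in $I$ generate a subgroup $W_I$ with longest element $w_I$.

The projection $Z=\pi(V)$ is characterized by
\begin{equation}\label{moreau}
V=Z-\sum_{\alpha\in\Pi}b_\alpha\alpha,\qquad Z_\alpha:=\ip\alpha Z\ge0,\qquad b_\alpha\ge0,\qquad b_\alpha Z_\alpha=0 .
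\end{equation}
It is $1$-Lipschitz, the gradient of $|\pi(V)|^2$ is $2\pi(V)$, and $Z=V_I$ for $I=I(Z)$. Distinct simple roots have non-positive inner products, so
\begin{equation}\label{sticky}
b_\alpha|\alpha|^2\ge-\ip\alpha V .
\end{equation}

Let $g_t(V)=(4\pi t)^{-r/2}e^{-|V|^2/4t}$, and let $g_t^I$ be the corresponding Gaussian on $\fa_I$. By the Cauchy--Schwarz inequality, the convolution $F$ of $g_t$ with a positive measure satisfies
\begin{equation}\label{convex}
F(V)\le e^{|Y|^2/4t}\sqrt{F(V+Y)F(V-Y)} .
\end{equation}
Moreover $F(V)e^{|V|^2/4t}$ is convex. So if $F$ is finite almost everywhere, it is finite and continuous.

\subsubsection{Heights and reduction theory}

A parabolic subgroup $R=N_RA_RM_R$ has \emph{type} $I$ if the Lie algebra of $A_R$ is $\fa_I$. The group ${}^0R=N_RM_R$ contains $\Gamma_R$. The horocyclic decomposition $X\cong N_R\times A_R\times X_R$ gives $1$-Lipschitz maps $H_R:X\to\fa_I$ and $z_R:X\to X_R$. The level sets of $H_R$ are the orbits of ${}^0R$. The boundary space $Y_R=\Gamma_R\backslash X_R$ has finite volume. On $N_R$-invariant functions, $\Delta=\Delta_{\fa_I}+2\partial_{\rho_I}+\Delta_{X_R}$. Hence $(H_R,z_R)$ maps the measure $h_t(x,y)\,dy$ to
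\begin{equation}\label{drift}
g^I_t\big(H_R(x)-2t\rho_I-H\big)\,dH\otimes h_t^{X_R}(z_R(x),z)\,dz .
\end{equation}

Each height $H_R$ is defined up to an additive constant. We choose the constants so that $H_{\gamma R\gamma^{-1}}(\gamma x)=H_R(x)$ for $\gamma\in\Gamma$, and $H_R=(H_P)_I$ for $P\subset R$. It suffices to choose them equivariantly for the maximal proper parabolic subgroups. After a fixed vector has been added to all $H_P$, reduction theory gives the following.

\begin{itemize}
\item[(R1)] There are finitely many classes $[R]$. Every $x\in X$ is $P$-reduced for some $P$. The map $\Gamma_P\backslash H_P^{-1}(\fa^+)\to M$ is proper, and its fibers have bounded cardinality.
\item[(R2)] The quotient $\Gamma_P\backslash{}^0P$ is compact, and $\Gamma_P\backslash H_P^{-1}(H)$ has bounded diameter for $H\in\fa^+$. For $R$ of type $I$, the diameter of the fiber of $\Gamma_R\backslash X\to\fa_I\times Y_R$ over $(H,z)$ tends to $0$ as $\min_{\alpha\notin I}\ip\alpha H\to\infty$, locally uniformly in $z$.
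\item[(R3)] Let $R$ have type $\{\alpha\}$, so that $Y_R$ has $\Q$-rank one. For $P\subset R$ write $H_P=H_R+\eta_P\,\alpha$. The $\eta_P$ are uniformly Lipschitz functions on $X_R$. For some $T_0\ge0$ the horoballs $\{\eta_P>T_0\}$ are pairwise disjoint. For each $T$ the set $Y_R(T)=\{z\in Y_R:\eta_P(z)\le T\text{ for all }P\subset R\}$ is compact.
\end{itemize}

For a $\Gamma_P$-invariant function $u\ge0$ we define the \emph{constant term}
\[
\cC_Pu(H)=\int_{\Gamma_P\backslash{}^0P}u(gx)\,dg\qquad(H_P(x)=H),
\]
where $dg$ is the invariant probability measure. Note that we average over $M_P$ as well as $N_P$. There is a constant $v_P>0$ with
\begin{equation}\label{volume}
\int_{\Gamma_P\backslash X}u=v_P\int_\fa\cC_Pu(H)\,e^{-2\ip\rho H}dH .
\end{equation}

\subsubsection{Relative positions}

The intersection $P\cap Q$ contains the centralizer of a maximal $\Q$-split torus $S$. The groups $P$ and $Q$ give two identifications $\iota_P,\iota_Q$ of the Lie algebra of $S$ with $\fa$. The \emph{relative position} is $w(P,Q)=\iota_P\iota_Q^{-1}\in W$. It is the Weyl distance of the rational Tits building and has these properties.

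\begin{itemize}
\item[(B1)] $w(P,Q)\in W_I$ if and only if $P$ and $Q$ lie in a common parabolic subgroup of type $I$.
\item[(B2)] Suppose that the length of $w_1w_2$ is the sum of the lengths of $w_1$ and $w_2$. Then $w(P,Q)=w_1w_2$ if and only if some $P'$ satisfies $w(P,P')=w_1$ and $w(P',Q)=w_2$. This $P'$ is unique.
\item[(B3)] If $R$ has type $I$, the positions $w(P,Q)$ with $P\subset R$ fill one coset in $W_I\backslash W$. Its shortest element occurs for exactly one $P$.
\end{itemize}
We put $W(P,Q)=\{w(P,Q'):Q'\in[Q]\}$.

\section{Two-sided bounds for constant terms and for the heat kernel}

\subsection{Constant terms}

For $w\in W$ and a Borel function $f\ge0$ on $\fa$, put
\[
E_w^{P,Q}f(x)=\sum_{Q'\in[Q],\ w(P,Q')=w}f(H_{Q'}(x)),\qquad\cM_w^{P,Q}f=\cC_P\big(E_w^{P,Q}f\big).
\]
The operator $\cM_w^{P,Q}$ depends only on $w$, $[P]$ and $[Q]$. It is non-zero exactly when $w\in W(P,Q)$. All terms below are non-negative, so sums and integrals may be rearranged freely. For $N=N_R$ we write $u^N(x)$ for the mean of $u(nx)$ over $(\Gamma\cap N)\backslash N$. If $P\subset R$ and $u$ is $\Gamma_P$-invariant, then so is $u^N$, and $\cC_Pu^N=\cC_Pu$.

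\begin{lemma}\label{measure}
\textup{(a)} If $R\supset P$ has type $I$ and $I\cap\Sigma(w)=\emptyset$, then $(E^{P,Q}_wf)^{N_R}=(\cM^{P,Q}_wf)\circ H_P$.

\textup{(b)} There is a positive measure $m_w^{P,Q}$ on $\fa$ such that, for $f=e^{\ip\rho\cdot}\phi$,
\begin{equation}\label{mw}
\cM_w^{P,Q}f(H)=e^{\ip\rho H}\int_\fa\phi\big(w^{-1}(H+Y)\big)\,dm_w^{P,Q}(Y).
\end{equation}
\end{lemma}

\begin{proof}
(a) Let $N=N_R$, and split the sum defining $E_w^{P,Q}f$ into orbits of $\Gamma\cap N$. Since $\Gamma\cap N\cap Q'$ is a lattice in $N\cap Q'$, the orbit of $Q'$ contributes to $(E^{P,Q}_wf)^N$ a constant multiple of
\[
F(x)=\int_{(N\cap Q')\backslash N}f(H_{Q'}(nx))\,dn .
\]
Take a maximal $\Q$-split torus $S\subset P\cap Q'$, and let $L$ be its centralizer in ${}^0P$. The group $L\,(N_P\cap Q')$ preserves $H_{Q'}$ and normalizes $N$ and $N\cap Q'$. It also preserves their Haar measures, because rational characters have modulus one on $L$ and $N_P\cap Q'$ is unipotent. So $F$ is invariant under this group, and also under $N$. By the hypothesis on $I$, the positive roots in the span of $I$ occur in $N_{Q'}$. Hence $N_P=N\,(N_P\cap Q')$, and $F$ is invariant under ${}^0P=N_PL$. Thus $(E_w^{P,Q}f)^N$ is a function of $H_P$, and applying $\cC_P$ identifies this function.

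(b) Take $R=P$ above. Let $a\in S$ with $\iota_P(\log a)=Y$. It translates $H_P$ by $Y$ and $H_{Q'}$ by $w^{-1}Y$. Conjugation by $a$ multiplies the measure on $(N\cap Q')\backslash N$ by $e^{\ip{\rho-w\rho}Y}$. Therefore
\[
\cM_w^{P,Q}f(H+Y)=e^{\ip{\rho-w\rho}Y}\cM_w^{P,Q}\big(f(\cdot+w^{-1}Y)\big)(H).
\]
Define $m_w^{P,Q}$ by \eqref{mw} at $H=0$. This identity then gives \eqref{mw} for all $H$.
\end{proof}

\begin{lemma}\label{factor}
Let $s=s_\alpha$ with $\alpha\in\Pi$, and let $sw$ be longer than $w$. Then
\[
m_{sw}^{P,Q}=\sum_{[P']}m_s^{P,P'}*s_*m_w^{P',Q}.
\]
\end{lemma}

\begin{proof}
By (B2), $E_{sw}^{P,Q}f$ is the sum of the $E_w^{P',Q}f$ over all $P'$ with $w(P,P')=s$. These $P'$ lie in the group $R\supset P$ of type $\{\alpha\}$, and $\alpha\notin\Sigma(w)$. Lemma \ref{measure}(a) gives
\[
(E_{sw}^{P,Q}f)^{N_R}=\sum_{w(P,P')=s}(\cM_w^{P',Q}f)\circ H_{P'}=\sum_{[P']}E_s^{P,P'}\big(\cM_w^{P',Q}f\big).
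\]
Now apply $\cC_P$ and insert \eqref{mw}.
\end{proof}

Let $\hat m_w$ be the image of the measure $\exp(\sum\kappa_\beta u_\beta)\,du$ on $[0,\infty)^{\Sigma(w)}$ under $u\mapsto\sum u_\beta\beta$. Let $\chi_D$ be the indicator function of the ball of radius $D$ around $0$ in $\fa$. For positive measures we write $m\approx m'$ if there are $C,D$ with
\[
m*\chi_1\le C\,m'*\chi_D\quad\text{and}\quad m'*\chi_1\le C\,m*\chi_D .
\]
This is an equivalence relation, compatible with finite sums, convolutions and the action of $W$. The next lemma is a coarse form of the equidistribution of expanding horospheres. We give a direct proof.

\begin{lemma}\label{rankone}
If $\alpha\in\Pi$ and $s=s_\alpha\in W(P,Q)$, then $m_s^{P,Q}\approx\hat m_s$.
\end{lemma}

\begin{proof}
Let $R\supset P$ have type $\{\alpha\}$ and put $\kappa=\kappa_\alpha$. For $Q'\subset R$ the difference $H_{Q'}-H_P$ takes values in $\R\alpha$. So $m_s^{P,Q}$ is the image under $u\mapsto u\alpha$ of a measure on $\R$, which we write as $e^{\kappa u}d\mu(u)$. It suffices to show that
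\begin{itemize}
\item[(i)] the support of $\mu$ is bounded below,
\item[(ii)] $\mu([b,b+1])\le C$ for all $b$,
\item[(iii)] $\mu([b-C,b+C])\ge c$ for all $b\ge0$.
\end{itemize}

Let $\cO$ be the $\Gamma_R$-orbit of $P$ and $\cO'=\{Q'\in[Q]:Q'\subset R\}$. For $A,B\subset\R$ and $z\in Y_R$, let $n(z,A)$ count the $P'\in\cO$ with $\eta_{P'}(z)\in A$. Let $n(z,A,B)$ count the pairs $(P',Q')\in\cO\times\cO'$ with $P'\ne Q'$, $\eta_{P'}(z)\in A$ and $\eta_{Q'}(z)\in B$. The volume of $\Gamma_R\backslash\{|H_R|\le1\}$ projects to a finite measure $\nu$ on $Y_R$ with full support.

Consider a level set of $H_P$ on which $\eta_P=h$. By \eqref{mw}, the mean number of $Q'\in\cO'\setminus\{P\}$ with $\eta_{Q'}\in B$ on this set is $\int1_B(-h-u)e^{2\kappa(h+u)}d\mu(u)$. Unfolding the sum over $\cO$ and using \eqref{volume}, we obtain a constant $c_0>0$ with
\begin{align}
\int n(z,A)\,d\nu(z)&=c_0\int_Ae^{-2\kappa h}dh,\label{one}\\
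\int n(z,A,B)\,d\nu(z)&=c_0\int\mathrm{Leb}\big(A\cap(-u-B)\big)\,e^{2\kappa u}d\mu(u).\label{two}
\end{align}

For $A=B=(T_0,\infty)$ the left side of \eqref{two} vanishes by (R3). This proves (i).

The $\eta_{P'}$ are uniformly Lipschitz. Averaging over the unit ball around $z$ and using \eqref{one} therefore gives $n(z,[-b,\infty))\le Ce^{2\kappa b}$ for all $b$ and all $z$ in the compact set $Y_R(T_0+1)$. Take $B=(T_0,T_0+1]$ and $A=[-b-T_0-2,\infty)$. By (R3), $n(z,A,B)$ is at most $n(z,A)$ and vanishes outside $Y_R(T_0+1)$. So the left side of \eqref{two} is at most $Ce^{2\kappa b}$. The right side is at least $c_0e^{2\kappa b}\mu([b,b+1])$. This proves (ii), for every class $[Q]$.

For (iii), let $A=[-b-1,-b]$ and $T\ge0$. At a point outside $Y_R(T)$ some $Q'\subset R$ has $\eta_{Q'}>T$, and it differs from every $P'$ counted by $n(z,A)$. Apply \eqref{two} with $B=(T,\infty)$, use (ii), and sum over the classes $[Q]$. This gives
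\[
\int_{Y_R\setminus Y_R(T)}n(z,A)\,d\nu(z)\le Ce^{2\kappa(b-T)} .
\]
Fix $T$ so large that this is at most half of \eqref{one}. Then $n(z,A)\ge ce^{2\kappa b}$ at some point of the compact set $Y_R(T)$.

The set $\cO'$ is not empty. It is infinite, by \eqref{one} with $A=\R$ applied to one of its orbits. Fix a unit ball in $X_R$ and two elements of $\cO'$. If $T_1$ is a large constant, then throughout the ball both elements have $|\eta_{Q'}|\le T_1$, and $n(z,[-b-T_1,-b+T_1])\ge ce^{2\kappa b}$ by the Lipschitz property. Now \eqref{two} gives $\mu([b-2T_1,b+2T_1])\ge c$.
\end{proof}

\begin{proposition}\label{model}
If $w\in W(P,Q)$, then $m_w^{P,Q}\approx\hat m_w$. Otherwise $m_w^{P,Q}=0$. Moreover $W(P,P)=W$, and for all $P,Q$, $x\in X$ and $\lambda\in\fa^+$,
\begin{equation}\label{heights}
\ip\lambda{H_Q(x)}\le\ip{w(P,Q)\lambda}{H_P(x)}+C|\lambda| .
\end{equation}
\end{proposition}

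\begin{proof}
For $w=1$ the first two claims are clear. Otherwise let $w=s_{\alpha_1}\cdots s_{\alpha_l}$ be reduced. Then $\Sigma(w)$ consists of the roots $\beta_j=s_{\alpha_1}\cdots s_{\alpha_{j-1}}\alpha_j$, and $\kappa_{\beta_j}=\kappa_{\alpha_j}$. Lemma \ref{factor} writes $m_w^{P,Q}$ as a finite sum of convolutions of $l$ measures carried by the lines $\R\beta_j$. By Lemma \ref{rankone}, each non-zero summand is $\approx\hat m_w$. The orbit $\cO$ in the last proof is infinite, so $m_s^{P,P}\ne0$ for each simple reflection $s$. Hence $m_w^{P,P}\ne0$.

Let $w=w(P,Q)$. If $f\ge0$ is continuous and $f(H_Q(x))>0$, then $\cM_w^{P,Q}f(H_P(x))>0$. So $wH_Q(x)-H_P(x)$ lies in the support of $m_w^{P,Q}$, hence within bounded distance of the cone spanned by $\Sigma(w)$. Since $w^{-1}\Sigma(w)$ consists of negative roots, \eqref{heights} follows.
\end{proof}

\subsection{The heat kernel}

Let $\bar k_t(x,H')$ be the constant term of $k_t(x,\cdot)$ along $Q$. We integrate $k_t(x,\cdot)$ against $\sum_{Q'\in[Q]}f\circ H_{Q'}$ in two ways, once by unfolding and \eqref{volume}, and once on $X$ by \eqref{drift}. Since $f$ is arbitrary,
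\begin{equation}\label{exact}
\begin{split}
v_Q\,\bar k_t(x,H')&=e^{2\ip\rho{H'}}\sum_{Q'\in[Q]}g_t\big(H_{Q'}(x)-2t\rho-H'\big)\\
&=e^{-t|\rho|^2+\ip\rho{H'}}\sum_{Q'\in[Q]}e^{\ip\rho{H_{Q'}(x)}}g_t\big(H_{Q'}(x)-H'\big).
\end{split}
\end{equation}
This holds for almost all $H'$, and so for all $H'$ by the remark after \eqref{convex}.

\begin{theorem}\label{main}
For $t\ge1$, $P$-reduced $x$ and $Q$-reduced $y$,
\[
k_t(x,y)=e^{O(1+d(x,y)/t)}\,\Theta_t^{P,Q}\big(H_P(x),H_Q(y)\big).
\]
\end{theorem}

\begin{proof}
Put $H=H_P(x)$, $H'=H_Q(y)$ and $\varepsilon=1+d(x,y)/t$. For $V\in\fa$ let
\[
F(V)=\sum_{w\in W(P,Q)}\int g_t(V-wH'+Y)\,dm_w^{P,Q}(Y),
\]
and define $\hat F$ in the same way with $\hat m_w$. By \eqref{exact} and \eqref{mw}, the mean of $k_t$ over $H_P^{-1}(V)\times H_Q^{-1}(H')$, taken modulo $\Gamma_P\times\Gamma_Q$, equals $v_Q^{-1}e^{-t|\rho|^2+\ip\rho{V+H'}}F(V)$. Hence (R2) and Lemma \ref{harnack} give, for bounded $Y$,
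\begin{equation}\label{kF}
k_t(x,y)=e^{O(\varepsilon)}e^{-t|\rho|^2+\ip\rho{H+H'}}F(H+Y).
\end{equation}
It remains to show that $\hat F(H)=e^{O(\varepsilon)}F(H)$.

By \eqref{convex} we have $F\le CF*\chi_1$ and $\hat F\le C\hat F*\chi_1$. Proposition \ref{model} then gives a constant $D$ with $F\le C\hat F*\chi_D$ and $\hat F\le CF*\chi_D$. The second inequality and \eqref{kF} show that
\[
\hat F(H+Y)\le e^{C\varepsilon}F(H)\qquad(|Y|\le2D).
\]
For $Y=0$ this is the upper bound. The first inequality gives some $Y$ with $|Y|\le D$ and $F(H)\le C\hat F(H+Y)$. Using \eqref{convex} again,
\[
F(H)^2\le C\hat F(H)\hat F(H+2Y)\le Ce^{C\varepsilon}\hat F(H)F(H).
\]
This is the lower bound.
\end{proof}

For the applications we complete the square in \eqref{Theta}:
\begin{equation}\label{square}
\Theta_t^{P,Q}(H,H')=\sum_{w\in W(P,Q)}e^{\ip\rho{H'+wH'}}J_w(H-2t\rho-wH'),
\end{equation}
where
\[
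J_w(V)=\int_{[0,\infty)^{\Sigma(w)}}g_t\Big(V+\sum u_\beta\beta\Big)e^{-\sum\delta_\beta u_\beta}du .
\]
With the notation \eqref{moreau}, put $\Psi_t(V)=e^{-|Z|^2/4t}\prod_{\alpha\in\Pi}(1+Z_\alpha/\sqrt t)^{-1}$.

\begin{lemma}\label{J}
For $t\ge1$, $V\in\fa$ and $w\in W$,
\[
J_w(V)\le C\,\Psi_t(V)\prod_{\alpha\in\Pi\setminus\Sigma(w)}\Big(\frac1{\sqrt t}+\frac{Z_\alpha}t\Big)\le C,\qquad J_{w_\Pi}(V)\ge e^{-C(1+|Z|/t)}\Psi_t(V).
\]
\end{lemma}

\begin{proof}
Write $\sum u_\beta\beta=\sum_{\alpha\in\Pi}a_\alpha\alpha$. Then $a_\alpha\ge0$, and
\[
\Big|V+\sum a_\alpha\alpha\Big|^2=|Z|^2+2\sum a_\alpha Z_\alpha+\Big|\sum(a_\alpha-b_\alpha)\alpha\Big|^2 .
\]
So the Gaussian in $J_w$ is bounded above and below by constant multiples of
\[
e^{-|Z|^2/4t}\prod_{\alpha\in\Pi}t^{-1/2}\exp\Big(-\frac{a_\alpha Z_\alpha}{2t}-c_1\frac{(a_\alpha-b_\alpha)^2}t\Big),
\]
with two different constants $c_1>0$. Fix the $u_\beta$ with $\beta\notin\Pi$. For $\alpha\in\Pi\cap\Sigma(w)$, the integral of the $\alpha$-th factor over $u_\alpha$ is at most $C\min(1,\sqrt t/Z_\alpha)$. Each remaining factor is at most
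\[
t^{-1/2}=(1+Z_\alpha/\sqrt t)^{-1}(t^{-1/2}+Z_\alpha/t).
\]
The integral over the other variables converges by \eqref{delta}. This proves the upper bounds.

For the lower bound, restrict the $u_\beta$ with $\beta\notin\Pi$ to $[0,1]$. Then each $a_\alpha$ ranges over a half-line containing $[C,\infty)$. If $Z_\alpha=0$, integrate over $b_\alpha+C+[0,\sqrt t]$. If $Z_\alpha>0$, then $b_\alpha=0$, and we integrate over $C+[0,\min(\sqrt t,t/Z_\alpha)]$.
\end{proof}

If $w\in W_I$, then $\Sigma(w)\subset\mathrm{span}\,I$ and
\begin{equation}\label{split}
J_w(V)=g_t^I(V_I)\,J_w^I(V^I).
\end{equation}
Here $J^I_w$ is the same integral for the root system spanned by $I$, and Lemma \ref{J} applies to it as well.

\begin{corollary}\label{onepoint}
Fix $x_0\in M$. Then \eqref{closed} holds for all $t\ge1$ and all $P$-reduced $y$.
\end{corollary}

\begin{proof}
By (R1) and (R2), the points $x_1$ with $H_P(x_1)=0$ are at bounded distance from $x_0$ in $M$, and $d(x_1,y)\le|H|+C$. Lemma \ref{harnack} and Theorem \ref{main} give
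\[
k_t(x_0,y)=e^{O(1+|H|/t)}\sum_{w\in W}J_w(H-2t\rho).
\]
Since $\pi(-2t\rho)=0$, we have $|Z|\le|H|$. Now apply Lemma \ref{J}.
\end{proof}

\section{The Martin compactification}

In this section we fix $a>0$ and $x_0\in M$. The Green function of $\Delta+a$ is $G_a(x,y)=\int_0^\infty e^{-at}k_t(x,y)\,dt$. We put $q(\xi)=|\rho+\xi|^2-|\rho|^2$.

\subsection{The Green function}

\begin{lemma}\label{saddle}
Let $\omega\in\fa^+$ be a unit vector and $\psi(\tau)=a\tau+|\pi(\omega-2\tau\rho)|^2/4\tau$ for $\tau>0$.

\textup{(a)} The function $\psi$ is convex and has a unique minimum point $\tau(\omega)$, which depends continuously on $\omega$. Uniformly in $\omega$, we have $\psi(\tau(\omega)+s)-\min\psi\asymp s^2$ for $|s|\le c$.

\textup{(b)} The function $\ip\cdot\omega$ has a unique maximum point $\xi(\omega)$ on $\{\xi\in\fa^+:q(\xi)\le a\}$. It satisfies $q(\xi(\omega))=a$, $\ip{\xi(\omega)}\omega=\min\psi$ and $I(\omega)\subset I(\xi(\omega))$.

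\textup{(c)} Let $\xi\in\fa^+$ with $q(\xi)=a$. Then $\xi(\omega)=\xi$ if and only if $\omega$ is a positive multiple of $\rho+\xi-\sum_{\alpha\in I(\xi)}b_\alpha\alpha$ for some $b_\alpha\ge0$.
\end{lemma}

\begin{proof}
Completing the square gives
\begin{equation}\label{dual}
\psi(\tau)=\max_{\xi\in\fa^+}\big(\ip\xi\omega+\tau(a-q(\xi))\big),
\end{equation}
and the maximum is attained only at $\xi_\tau=\pi(\omega/2\tau-\rho)$. So $\psi$ is convex and $\psi'(\tau)=a-q(\xi_\tau)$. We have $\psi(1)\le a+1$ and $\psi(\tau)\ge a\tau+(1-2\tau|\rho|)_+^2/4\tau$. Hence the minimum points lie in a fixed compact subset of $(0,\infty)$. At such a point $q(\xi_\tau)=a$, so $|\xi_\tau|\ge c$ in a neighborhood of uniform size.

The $\tau$-axis splits into finitely many intervals on which $I=I(\xi_\tau)$ is constant. On each of them $\xi_\tau=\omega_I/2\tau-\rho_I$ and
\[
\psi''(\tau)=\frac{|\omega_I|^2}{2\tau^3}=\frac{2|\xi_\tau+\rho_I|^2}\tau\ge\frac{2|\xi_\tau|^2}\tau .
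\]
So $\psi''\asymp1$ near a minimum point. This gives uniqueness, hence continuity, and proves (a).

Let $\tau=\tau(\omega)$. If $\xi\in\fa^+$ and $q(\xi)\le a$, then \eqref{dual} gives $\ip\xi\omega\le\psi(\tau)=\ip{\xi_\tau}\omega$, with equality only for $\xi=\xi_\tau$. Thus $\xi(\omega)=\xi_\tau$. The inclusion $I(\omega)\subset I(\xi_\tau)$ follows from \eqref{sticky}. Finally, if $q(\xi)=a$, the formula for $\psi'$ shows that $\xi(\omega)=\xi$ exactly when $\xi=\xi_{\tau'}$ for some $\tau'>0$. By \eqref{moreau} this is (c).
\end{proof}

\begin{theorem}\label{green}
Let $y$ be $P$-reduced, $H=H_P(y)$ and $\xi=\xi(H/|H|)$. For $|H|\ge C$,
\[
G_a(x_0,y)\asymp|H|^{1/2}\,e^{-\ip\xi H}\prod_{\alpha\in\Pi}\big(1+|H|^{1/2}\ip\alpha\xi\big)^{-1}.
\]
\end{theorem}

\begin{proof}
Put $L=|H|$, $\omega=H/L$, $t=\tau L$ and $s=\tau-\tau(\omega)$. For $t\ge1$, Corollary \ref{onepoint} reads
\[
e^{-at}k_t(x_0,y)=e^{O(1+1/\tau)}e^{-L\psi(\tau)}\prod_\alpha\big(1+2\sqrt{\tau L}\,\ip\alpha{\xi_\tau}\big)^{-1}.
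\]
Let $\epsilon$ be small. For $\tau\le\epsilon$ we have $\psi(\tau)\ge1/(16\tau)$. So for large $L$ the integrand is at most $Ce^{-L/(32\epsilon)}$ on $[1,\epsilon L]$, and by \eqref{small} also on $(0,1]$. Fix $\epsilon$ with $1/(32\epsilon)\ge a+2$, and recall that $\min\psi\le a+1$. For $\tau\ge\epsilon$ the factor $e^{O(1+1/\tau)}$ is bounded, and $\psi(\tau)-\min\psi\ge c\min(s^2,|s|)$ by convexity. Therefore
\begin{equation}\label{tail}
\int_{|s|\ge L^{-1/3}}e^{-at}k_t(x_0,y)\,dt\le Ce^{-\ip\xi H-cL^{1/3}} .
\end{equation}
For $|s|\le L^{-1/3}$ we have $|\xi_\tau-\xi|\le C|s|$. So the product above agrees with the product in the theorem up to a factor $C(1+\sqrt L|s|)^r$ in either direction. Integration with $dt=L\,ds$ and Lemma \ref{saddle}(a) finish the proof.
\end{proof}

\subsection{Positive Eisenstein series}

Let $\xi\in\fa^+$ with $q(\xi)=a$, and let $R$ be a parabolic subgroup of type $I=I(\xi)$. By Godement's criterion \cite{HC,La}, the Eisenstein series
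\[
E_{R,\xi}(x)=\sum_{R'\in[R]}e^{\ip{2\rho_I+\xi}{H_{R'}(x)}}
\]
converges locally uniformly. It satisfies $(\Delta+a)E_{R,\xi}=0$. A positive solution is \emph{minimal} if every positive solution below it is a multiple of it. The minimal solutions were found in \cite{JM}. We include a proof of the facts we need.

\begin{lemma}\label{eisenstein}
\textup{(a)} There are constants $c_w\ge0$ with
\[
\cC_QE_{R,\xi}(H)=\sum_{w:\,I\subset\Sigma(w)}c_w\,e^{\ip\rho H+\ip{\rho+\xi}{wH}} .
\]
Here $c_w>0$ if and only if $w\in W(P,Q)$ for some $P\subset R$.

\textup{(b)} The series of distinct pairs $([R],\xi)$ are not proportional.

\textup{(c)} Each $E_{R,\xi}$ is minimal.
\end{lemma}

\begin{proof}
(a) Let $f=e^{\ip{2\rho_I+\xi}\cdot}$. By (B3), $E_{R,\xi}=\sum_v\sum_{[P]}E_{v^{-1}}^{Q,P}f$. Here $v$ runs through the shortest elements of the cosets $W_Iv$, and $[P]$ through the classes with a member contained in $R$. Since $2\rho_I+\xi=\rho+w_I(\rho+\xi)$, formula \eqref{mw} shows that $v$ contributes the term with $w=w_Iv$. These $w$ are exactly the elements with $I\subset\Sigma(w)$. The contribution is non-zero exactly when the coset $W_Iv$ occurs in (B3) for some $R'\in[R]$. This is the stated condition.

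(b) Since $\rho+\xi$ is an interior point of $\fa^+$, the exponent $w^{-1}(\rho+\xi)$ determines both $w$ and $\xi$. Also $c_{w_I}>0$ exactly when $Q$ lies in a member of $[R]$. So the constant terms determine $\xi$ and $[R]$.

(c) Let $E=E_{R,\xi}$, and let $0<u\le E$ solve $(\Delta+a)u=0$. By the elliptic Harnack inequality and interior estimates, positive solutions on $X$ have bounded logarithmic gradient. So $\phi=u/E$ is bounded and Lipschitz. Also $u$ grows at most exponentially, and therefore $e^{-t\Delta}u=e^{at}u$. Put $e_R=f\circ H_R$ and
\[
d\nu_t^x(y)=e^{-at}h_t(x,y)\,e_R(y)\,e_R(x)^{-1}dy .
\]
Then for all $t>0$,
\begin{equation}\label{mixture}
u(x)=\sum_{\gamma\in\Gamma_R\backslash\Gamma}e_R(\gamma x)\,\nu_t^{\gamma x}(\phi).
\end{equation}
By \eqref{drift}, $\nu_t^x$ is a probability measure whose image on $\fa_I\times Y_R$ is a product. The first factor is a Gaussian with covariance $2t$ and mean $H_R(x)+2t(\rho_I+\xi)$. The second is the heat kernel measure of $Y_R$. It converges in total variation to the normalized volume, because $Y_R$ is connected and has finite volume. Hence the images of $\nu_t^x$ and $\nu_t^{x'}$ approach each other in total variation as $t\to\infty$.

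Since $\ip\alpha{\rho_I+\xi}>0$ for $\alpha\notin I$, (R2) and the Lipschitz property give $\nu_t^x(|\phi-\phi^{N_R}|)\to0$. The function $\phi^{N_R}$ is a bounded function on $\fa_I\times Y_R$. So $\nu_t^x(\phi)-\nu_t^{x'}(\phi)\to0$ for all $x,x'$. Along a suitable sequence of times, $\nu_t^x(\phi)$ thus converges to a constant independent of $x$. Dominated convergence in \eqref{mixture} shows that $u$ is this constant times $E$.
\end{proof}

\subsection{Convergence of the Martin kernels}

The geodesic boundary $M(\infty)$ is the quotient of the rational Tits building by $\Gamma$ \cite{JM}. Its points are the classes $[P,\omega]$, where $\omega\in\fa^+$ is a unit vector. We have $[P,\omega]=[P',\omega']$ if $\omega=\omega'$ and the parabolic subgroups of type $I(\omega)$ containing $P$ and $P'$ are $\Gamma$-conjugate. A sequence of $P$-reduced points $y_n$ with heights $H_n$ converges to $[P,\omega]$ in $M\cup M(\infty)$ if
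\begin{equation}\label{conv}
|H_n|\to\infty\quad\text{and}\quad H_n/|H_n|\to\omega .
\end{equation}
A sequence going to infinity converges in the Martin compactification if $G_a(\cdot,y_n)/G_a(x_0,y_n)$ converges locally uniformly. The limit functions form the Martin boundary.

\begin{theorem}\label{martin}
\textup{(a)} Let $y_n$ satisfy \eqref{conv}, let $\xi=\xi(\omega)$, and let $R\supset P$ have type $I(\xi)$. Then, locally uniformly in $x$,
\[
\frac{G_a(x,y_n)}{G_a(x_0,y_n)}\longrightarrow\frac{E_{R,\xi}(x)}{E_{R,\xi}(x_0)} .
\]

\textup{(b)} The Martin boundary consists exactly of the normalized series $E_{R,\xi}$ with $q(\xi)=a$. All its points are minimal, and it is homeomorphic to $M(\infty)$.

\textup{(c)} The identity of $M$ extends to a continuous map from $M\cup M(\infty)$ onto the Martin compactification. The fiber over $E_{R,\xi}$ consists of the $[P,\omega]$ with $P\subset R$ and $\omega$ as in Lemma \ref{saddle}\textup{(c)}. The map is injective if and only if $r=1$.
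\end{theorem}

\begin{proof}
(a) Let $x$ be $Q$-reduced with height $H'$. Put $L_n=|H_n|$ and $I=I(\xi)$. We apply \eqref{tail} with $x$ in place of $x_0$. By Theorem \ref{green}, the times with $|t/L_n-\tau(H_n/L_n)|\ge L_n^{-1/3}$ contribute $o(G_a(x_0,y_n))$ to $G_a(x,y_n)$. So there are times $t_n$ with $t_n/L_n\to\tau(\omega)$ and
\[
\limsup_n\frac{G_a(x,y_n)}{G_a(x_0,y_n)}\le\limsup_n\frac{k_{t_n}(x,y_n)}{k_{t_n}(x_0,y_n)} .
\]
Put $V_n=H_n-2t_n\rho$, so that $\pi(V_n)/2t_n\to\xi$. We have $\limsup d(x,y_n)/t_n\le1/\tau(\omega)$. Theorem \ref{main} and Corollary \ref{onepoint} therefore bound the right side by
\[
C\limsup_n\sum_{w\in W(P,Q)}e^{\ip\rho{H'+wH'}}\,\frac{J_w(V_n-wH')}{\Psi_{t_n}(V_n)},
\]
where $C$ does not depend on $x$.

Since $\pi$ is Lipschitz and $|\pi|^2$ has gradient $2\pi(\cdot)$,
\[
\Psi_{t_n}(V_n-wH')/\Psi_{t_n}(V_n)\to e^{\ip\xi{wH'}} .
\]
The additional product in Lemma \ref{J} tends to $\prod_{\alpha\in\Pi\setminus\Sigma(w)}2\ip\alpha\xi$, which vanishes unless $I\subset\Sigma(w)$. With Lemma \ref{eisenstein}(a) we obtain
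\[
\limsup_n\frac{G_a(x,y_n)}{G_a(x_0,y_n)}\le C\sum_{\substack{w\in W(P,Q)\\ I\subset\Sigma(w)}}e^{\ip\rho{H'}+\ip{\rho+\xi}{wH'}}\le C\,\cC_QE_{R,\xi}(H')\le C\,E_{R,\xi}(x).
\]
The last step uses (R2) and the fact that $\log E_{R,\xi}$ is Lipschitz. The constants are still independent of $x$.

By the Harnack inequality the ratios on the left form a normal family. Each limit is a positive solution that equals $1$ at $x_0$ and is bounded by $CE_{R,\xi}$. Lemma \ref{eisenstein}(c) identifies it.

(b) and (c). By (R1), every sequence going to infinity in $M$ has a subsequence with lifts satisfying \eqref{conv}. The limit in (a) depends only on $[P,\omega]$, because $I(\omega)\subset I(\xi(\omega))$. So every sequence in $M$ that converges in $M\cup M(\infty)$ converges in the Martin compactification. Both spaces are compact and metrizable, so the identity extends to a continuous surjection. Lemmas \ref{saddle}(c) and \ref{eisenstein}(b) give the fibers, and Lemma \ref{eisenstein}(c) gives minimality.

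Each $\xi\in\fa^+$ with $q(\xi)=a$ occurs, for example for $\omega=(\rho+\xi)/|\rho+\xi|$. This choice also shows that the normalized series depends continuously on $\xi$ for fixed $P$. Each ray in $\fa^+$ meets $\{q=a\}$ exactly once. Hence $[P,\xi/|\xi|]\mapsto E_{R,\xi}/E_{R,\xi}(x_0)$ is a continuous bijection from $M(\infty)$ to the Martin boundary, and so a homeomorphism.

If $r=1$, then $I(\xi)$ is empty and the fibers are points. If $r\ge2$, choose $\xi$ with $I=I(\xi)\ne\emptyset$. The vectors $\rho+\xi$ and $\rho_I+\xi$ then define two different points of one fiber.
\end{proof}

\section{Heat dynamics}

\subsection{$\boldsymbol{L^p}$ norms of the heat kernel}

With the notation \eqref{moreau}, put $D_I(V)=\sum_{\alpha\in I}Z_\alpha+\sum_{\alpha\notin I}b_\alpha$. This vanishes for $I=I(Z)$, and $|V_I-Z|\le CD_I(V)$. For $\lambda$ in a compact subset of the interior of $\fa^+$ we have
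\begin{equation}\label{DI}
\ip\lambda Z-\ip{\lambda_I}V=\ip{\lambda^I}Z+\sum_{\alpha\notin I}b_\alpha\ip{\lambda_I}\alpha\asymp D_I(V).
\end{equation}
We first bound exponential moments of the height. The function $U$ in the proof is a time dependent version of the drift functions of Eskin and Margulis \cite{EM}.

\begin{lemma}\label{moments}
Let $\lambda$ and $2\rho-\lambda$ lie in a fixed compact subset of the interior of $\fa^+$. For all $Q$, all $t>0$ and all $P$-reduced $x$ with height $H$,
\[
\int_{\fa^+}e^{\ip{\lambda-2\rho}{H'}}\,\bar k_t(x,H')\,dH'\le C\sum_{I\subset\Pi}e^{\ip{\lambda_I}{H-t(2\rho-\lambda)}} .
\]
\end{lemma}

\begin{proof}
Define $\Gamma$-invariant functions
\[
\varphi_I(x)=\sup_{Q'}\ip{\lambda_I}{H_{Q'}(x)},\qquad U_I(t,x)=e^{\varphi_I(x)-t\ip{\lambda_I}{2\rho-\lambda}},\qquad U=\sum_IU_I,
\]
where $Q'$ runs through all minimal parabolic subgroups. By \eqref{heights}, $0\le\varphi_I(x)-\ip{\lambda_I}H\le C$. In particular $\varphi_I$ is finite and Lipschitz. Put $V=H-t(2\rho-\lambda)$. Then \eqref{DI} gives $U_I(t,x)\le Ce^{-cD_I(V)}U(t,x)$.

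Let $I\ne\Pi$ and $\ell=\min_{\alpha\notin I}\ip\alpha H$. If $w=w(P,Q')\in W_I$, then $\ip{\lambda_I}{H_{Q'}}=\ip{\lambda_I}{H_P}$ on $X$ by (B1). If $w\notin W_I$, write $\lambda_I-w\lambda_I=\sum a_\alpha\alpha$ with $a_\alpha\ge0$. The stabilizer of $\lambda_I$ is $W_I$, so
\[
\sum_{\alpha\notin I}a_\alpha\ip{\lambda_I}\alpha=\tfrac12|\lambda_I-w\lambda_I|^2\ge c .
\]
Hence \eqref{heights} gives $\ip{\lambda_I}{H_{Q'}(x)}\le\ip{\lambda_I}H-c\ell+C$. It follows that for all $y\in X$,
\[
e^{\varphi_I(y)}\le e^{\ip{\lambda_I}{H_P(y)}}+Ce^{\ip{\lambda_I}H-c\ell+Cd_X(x,y)} .
\]
Integrating against $h_1(x,y)\,dy$ and using \eqref{drift}, we get
\[
\big(e^{-\Delta}U_I(t,\cdot)\big)(x)\le(1+Ce^{-c\ell})\,U_I(t+1,x).
\]
By \eqref{sticky}, $\ell+CD_I(V)\ge ct$. So $e^{-c\ell}U_I(t+1,x)\le Ce^{-c't}U(t+1,x)$ with $c'>0$. Since $U_\Pi=1$, summing over $I$ gives
\[
e^{-\Delta}U(t,\cdot)\le(1+Ce^{-c't})\,U(t+1,\cdot)\quad\text{on }M.
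\]
The product of these factors over $t=0,1,2,\dots$ converges. Also $e^{-s\Delta}U(t,\cdot)\le CU(t,\cdot)$ for $0\le s\le1$, because $\log U(t,\cdot)$ is uniformly Lipschitz. Thus $e^{-t\Delta}U(0,\cdot)\le CU(t,\cdot)$ for all $t$. By (R1) and \eqref{volume}, the integral in the lemma is at most $C\big(e^{-t\Delta}U_\emptyset(0,\cdot)\big)(x)$, and the claim follows.
\end{proof}

\begin{theorem}\label{Lp}
Let $1<p<\infty$. Then \eqref{Lpformula} holds uniformly for $t\ge1$ and $P$-reduced $x$.
\end{theorem}

\begin{proof}
Put $\theta=2/p'$, $V=H-(2-\theta)t\rho$ and $Z=\pi(V)$. The right side of \eqref{Lpformula} is $\sum_IA_I$, where
\[
A_I=t^{-r_I/2p'}e^{\theta\ip{\rho_I}V}.
\]

\emph{Upper bound.} Fix $Q$. For $H'\in\fa^+$ let
\[
\phi(H')=e^{(\theta-2)\ip\rho{H'}}\sup_{H_Q(y)=H'}k_t(x,y),\qquad\Phi(H')=e^{(\theta-2)\ip\rho{H'}}\,\bar k_{t+1}(x,H').
\]
By (R1) and \eqref{volume} it suffices to bound $\|\phi\|_{L^p(\fa^+)}$. For $J\subset\Pi$ let $\Omega_J$ be the set of $H'\in\fa^+$ for which $\ip\alpha{H'}\le\sqrt t$ holds exactly when $\alpha\in J$. Let $B_J$ be the integral of $\Phi$ over
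\[
\Omega_J'=\{H'\in\fa^+:\ip\alpha{H'}\le\sqrt t+1\text{ for all }\alpha\in J\}.
\]

Take $Y_1=\sum_{\alpha\in J}y_\alpha\varpi_\alpha$ with $0\le y_\alpha\le1$, and $Y_2=\sum_{\alpha\notin J}y_\alpha\varpi_\alpha$ with $|y_\alpha|\le\sqrt t$. By \eqref{exact}, $\Phi$ satisfies \eqref{convex}. Together with \eqref{moser} and (R2) this gives
\[
\phi(H')\le C\Phi(H'+Y_1)\le C\big(\Phi(H'+Y_1+Y_2)+\Phi(H'+Y_1-Y_2)\big).
\]
For $H'\in\Omega_J$ the points on the right lie in $\Omega'_J$. Averaging over $Y_1$ and $Y_2$ shows that $\phi\le Ct^{-r_J/2}B_J$ on $\Omega_J$. Also $\int_{\Omega_J}\phi\le CB_J$. Therefore
\begin{equation}\label{interp}
\|\phi\|_{L^p(\Omega_J)}\le Ct^{-r_J/2p'}B_J .
\end{equation}

Let $\zeta=\epsilon t^{-1/2}\sum_{\alpha\in J}\alpha$ with a small constant $\epsilon>0$. The function $\ip\zeta\cdot$ is bounded on $\Omega_J'$. So Lemma \ref{moments} with $\lambda=\theta\rho-\zeta$ gives
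\[
B_J\le C\sum_I\exp\big(\theta\ip{\rho_I}V-\ip\zeta{V_I+\theta t\rho_I}\big).
\]
If $I\supset J$, then $\zeta\perp\fa_I$ and $r_I\le r_J$, so the term contributes at most $CA_I$ to \eqref{interp}. If $I\not\supset J$, then $\ip\zeta{\theta t\rho_I}\ge c\epsilon\sqrt t$ and
\[
\ip\zeta{V_I}\ge\ip\zeta Z-C\epsilon D_I(V)\ge-C\epsilon D_I(V).
\]
For small $\epsilon$, \eqref{DI} now bounds the term by $e^{\theta\ip\rho Z-c\epsilon\sqrt t}\le CA_{I(Z)}$. This proves the upper bound.

\emph{Lower bound.} The left side of \eqref{Lpformula} decreases in $t$, and the right side changes by a bounded factor in bounded time. So we may assume that $t$ is large. Choose $I$ with $A_I$ maximal. From $A_I\ge A_{I(Z)}$ and \eqref{DI} we get $D_I(V)\le C\log t$. Consider the points $y$ with height
\[
H_P(y)=H'=V_I+\theta t\rho_I+Y,\qquad Y=\sum_{\alpha\in\Pi}y_\alpha\varpi_\alpha,
\]
where $0\le y_\alpha\le1$ for $\alpha\in I$ and $0\le y_\alpha\le\sqrt t$ for $\alpha\notin I$. Since $V_I=Z+O(\log t)$, these points are $P$-reduced. Since $|Z-H|\le Ct$, they satisfy $d(x,y)\le Ct$.

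We keep only the term $w=w_I$ in \eqref{square} and use \eqref{split}. The component of $H-2t\rho-w_IH'$ in the span of $I$ is
\[
-\sum_{\alpha\in I}b_\alpha\alpha-\theta t\rho^I+O(\log t).
\]
For large $t$ this is a non-positive combination of $I$. So its projection to the chamber of $I$ is zero, and $J^I_{w_I}\ge c$ at this point by Lemma \ref{J}. The component in $\fa_I$ is $-2\theta t\rho_I-Y_I$. As $(H')^I$ is bounded, Theorem \ref{main} gives
\[
e^{(\theta-2)\ip\rho{H'}}k_t(x,y)\ge c\,e^{\theta\ip{\rho_I}{H'}}g_t^I(2\theta t\rho_I+Y_I)\ge c\,t^{-r_I/2}e^{\theta\ip{\rho_I}V}.
\]
These $H'$ fill a set of measure $\asymp t^{r_I/2}$. By (R1) and \eqref{volume}, $\|k_t(x,\cdot)\|_p\ge cA_I$.
\end{proof}

\subsection{The time needed to reach equilibrium}

For a $P$-reduced point $x$ with height $H$, put
\[
T(x)=\max_{\alpha\in\Pi}\frac{\ip{\varpi_\alpha}H}{2\ip{\varpi_\alpha}\rho}.
\]
This is the first time $t$ at which $\pi(H-2t\rho)=0$. We have $T(x)\asymp|H|$. By \eqref{heights}, another choice of $P$ changes $T(x)$ by a bounded amount.

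\begin{corollary}\label{cutoff}
Let $1\le p<\infty$, let $x_n\to\infty$ in $M$, and let $t_n>0$. Put $T_n=T(x_n)$ and
\[
\varepsilon_n=\big\|k_{t_n}(x_n,\cdot)-\vol(M)^{-1}\big\|_{L^p},\qquad
s_n=\begin{cases}(t_n-T_n)/\sqrt{T_n}&\text{if }p=1,\\(t_n-pT_n)/\log T_n&\text{if }p>1.\end{cases}
\]

\textup{(a)} If $s_n\to+\infty$, then $\varepsilon_n\to0$.

\textup{(b)} If $s_n\to-\infty$, then $\varepsilon_n\to2$ for $p=1$ and $\varepsilon_n\to\infty$ for $p>1$.
\end{corollary}

\begin{proof}
The distance to equilibrium decreases in time, so we may assume $t_n-pT_n=o(T_n)$.

Let $p>1$. At $t=pT_n$ all exponents in \eqref{Lpformula} are non-positive, so the norm is bounded. The eigenvalue $0$ is simple and isolated in the $L^2$ spectrum of $M$ (see \cite[Section 2.2.3]{JW}). By interpolation, $e^{-t\Delta}$ converges to the mean in the operator norm of $L^p$. This gives (a). For (b), let $\alpha$ attain the maximum in $T_n$. The term $I=\Pi\setminus\{\alpha\}$ in \eqref{Lpformula} is at least $t_n^{-1/2}e^{c(pT_n-t_n)}$, which tends to infinity.

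Let $p=1$, and write $H$ for the height of $x_n$. In case (b), \eqref{moreau} gives $\ip{\varpi_\alpha}{\pi(V)}\ge\ip{\varpi_\alpha}V$, so $|\pi(H-2t_n\rho)|\ge c(T_n-t_n)$. By Corollary \ref{onepoint} and Lemma \ref{harnack}, $k_{t_n}(x_n,\cdot)\to0$ locally uniformly. Hence $\varepsilon_n\to2$.

In case (a), put $t=(t_n+T_n)/2$. Given $w$, let $I$ be the smallest set with $w\in W_I$. Then $w\varpi_\alpha\ne\varpi_\alpha$ for all $\alpha\in I$. So $\rho-w^{-1}\rho$ is a combination of $I$ with positive coefficients, and $\ip\rho{H'-wH'}\ge c|(H')^I|$ for $H'\in\fa^+$. Theorem \ref{main}, \eqref{split} and Lemma \ref{J} give, for $Q$-reduced $y$ with height $H'$,
\[
e^{-2\ip\rho{H'}}k_t(x_n,y)\le C\sum_{I\subset\Pi}e^{C|H'|/t-c|(H')^I|}\,g_t^I(2t\rho_I-H_I+H'_I).
\]
For large $n$ the term $I=\Pi$ is bounded by a fixed integrable function of $H'$. Let $I\ne\Pi$. For $\lambda\in\fa_I\cap\fa^+$ we have $\ip{2t\rho_I-H_I}\lambda\ge2(t-T_n)\ip\rho\lambda$. Hence
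\[
|2t\rho_I-H_I+H'_I|^2\ge c(t-T_n)^2+|H_I'|^2,
\]
and the integral of this term over $\fa^+$ is $O(e^{-cs_n^2})$. Thus $k_t(x_n,\cdot)\le F+F_n$ with a fixed $F\in L^1(M)$ and $\|F_n\|_1\to0$. By the semigroup property,
\[
\varepsilon_n\le\int_MF(y)\,\big\|k_{t_n-t}(y,\cdot)-\vol(M)^{-1}\big\|_1\,dy+2\|F_n\|_1 .
\]
Since $t_n-t\to\infty$, the right side tends to $0$ by dominated convergence.
\end{proof}

\end{document}
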